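\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Convergence of the planar Yang--Mills beta function and of the planar Banks--Zaks expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The minimally subtracted beta function of planar Yang--Mills theory is shown to be a convergent series in the 't~Hooft coupling, so it has no renormalons. In the Veneziano limit of QCD, the Banks--Zaks expansions of the mass anomalous dimension and of the slope of the beta function are also shown to converge. Both results come from writing the sum of all planar graphs as a system of single scale Dyson--Schwinger equations, expanding in the Taylor coefficients of its kernels, and summing the expansion at a fixed point of the renormalization group.
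\end{abstract}

\maketitle

\section{Introduction}

Perturbative series in quantum field theory have two well known sources of divergence. The number of Feynman graphs grows factorially, and so can the renormalized value of a single graph. The second effect is called a renormalon \cite{Beneke}. The planar limit of a gauge theory \cite{tH74,Ven} removes the first source. It is widely assumed, without proof, that minimal subtraction removes the second from the beta function and the anomalous dimensions; see \cite{BP} for a recent discussion.

One may therefore ask whether the planar beta function converges. Di Pietro and Serone \cite[Section 2]{DS} record this as unknown for QCD with $N$ colours and $N_f$ flavours, in the limit $N\to\infty$ with $f=N_f/N$ fixed. They record the same for the Banks--Zaks expansion \cite{BZ}, which gives the exponents of the infrared fixed point as series in $11/2-f$. In both cases they consider divergence more plausible.

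The beta function is known to five loops \cite{BCK,HRUVV}, and its first correction at large $N_f$ converges \cite{Gracey}. For planar graphs of all orders, 't~Hooft proved convergence of the sum over graphs without divergent subgraphs \cite{tH82}. He \cite{tH83} and Rivasseau \cite{Riv} then constructed massive planar models by expanding in the running couplings of all scales at once; see also \cite{GN}. These expansions do not decide the question, because rewriting them in terms of the coupling at one scale brings the factorials back. For a long-range model of fermions, Giuliani, Mastropietro and Rychkov \cite{GMR} proved that the fixed point is analytic in the distance from marginality.

We take the form of our equations from the work of Hihn and Yeats \cite{HY}, which extends \cite{MY}. They solve single scale Dyson--Schwinger equations by sums of monomials in the Taylor coefficients of the regularized primitive integrals, indexed by chord diagrams. Their key step is a bridge equation, which matches each derivative falling on a primitive with a step of the renormalization group recursion. Several insertion places are treated in \cite{OY}. We also expand in Taylor coefficients and use this recursion, though we will not need the chord diagrams. At a fixed point the recursion becomes a multiplication, so the monomials sum to values of the regularized integrals.

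We bring the full planar gauge theory, with no truncation, into a form where this applies. Theorem~\ref{thm YM} shows that the minimally subtracted beta function converges for $f=0$, that is, in the 't~Hooft limit. Theorem~\ref{thm BZ} shows that the planar Banks--Zaks expansions of the exponents converge, contrary to the expectation in \cite{DS}. We do not decide whether the beta function itself converges for $f\ne0$.

Several other ideas are borrowed. Subtracting only the subgraphs of high momentum comes from \cite{tH83,Riv,GN}, subtracting in Schwinger parameters from \cite{BeZu}, and converting power counting into decay at each vertex from \cite{FMRS}. Linearizing Dyson--Schwinger equations at a critical point, and recovering minimally subtracted functions from the exponents, is the method of \cite{VPH,Gracey}.

\medskip

Section~\ref{sec DSE} shows the mechanism on one equation, and Section~\ref{sec gauge} states the standard facts about gauge theory that we use. Section~\ref{sec clusters} introduces skeletons and their clusters. Section~\ref{sec weights} bounds the subtracted integrands, also in complex dimension. The Dyson--Schwinger system is derived in Section~\ref{sec decomposition} and renormalized in Section~\ref{sec bridge}. Section~\ref{sec main} proves the two theorems, and we close with the questions that remain.

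\section{Dyson--Schwinger equations}\label{sec DSE}

The dimension is $d=4-2\eps$ and $X$ is the bare coupling. We work with power series in $X$ whose coefficients are Laurent series in $\eps$. The derivative with respect to the logarithm of a squared length is
\[
D=\tfrac{\eps}{2}X\partial_X .
\]
Let $K(\rho_1,\dots,\rho_k;\eps)=\sum_jK_j(\eps)\rho^j$ be holomorphic near $0$. For series $y_i=\sum_ny_{i,n}X^n$ put
\begin{equation}\label{bracket}
K\langle y_1,\dots,y_k\rangle=\sum_{n_1,\dots,n_k}K\Big(\frac{n_1\eps}2,\dots,\frac{n_k\eps}2;\eps\Big)\prod_iy_{i,n_i}X^{n_i}
=\sum_jK_j(\eps)\prod_iD^{j_i}y_i .
\end{equation}
The last sum converges $\eps$-adically at each order in $X$. For $k=1$ we write $K(D)y$.

\begin{example}
Up to signs, the equation of \cite{HY} with one primitive is, after differentiating and continuing to dimension $d$,
\[
Dy=K(D)\big(X^2y^{1-s}\big).
\]
Put $\theta=Dy/y$ and $h=X^2y^{-s}$. Then
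\[
\theta=\sum_jK_j\,(D+\theta)^jh,\qquad Dh=(\eps-s\theta)h .
\]
At $\eps=0$ we have $D+\theta=\theta\,(1-sh\partial_h)$. This is the operator that \cite{HY} realizes by inserting a root share into a chord diagram, and its iterates produce factorials. At the fixed point $\eps=s\theta$ the derivation $D$ vanishes. The sum then reduces to the analytic equation $\theta=hK(\theta;s\theta)$.
\end{example}

\section{Planar gauge theory}\label{sec gauge}

We consider Euclidean $SU(N)$ gauge theory in Landau gauge with $N_f$ massless quarks, as $N\to\infty$ with $f=N_f/N$ fixed. The gluon $A$, ghost $c$ and quark $\psi$ have dimensions $[A]=[c]=1$ and $[\psi]=3/2$. We add a flavour non-singlet source $m$ for $\bar\psi\psi$, with $[m]=1$, which occurs only as an external leg. The gluon Lagrangian is $\frac N4\Tr F_{\mu\nu}^2$, where $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu-iX[A_\mu,A_\nu]$. Loop momenta are integrated with $d^dk/\pi^{d/2}$.

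The planar one-particle irreducible functions are sums over bridgeless connected graphs drawn in a disc, with the external legs in a given order on the boundary. Gluons attach to a quark line on its left, and the source attaches to the open quark line on its right. Ghost loops have weight $-1$, quark loops have weight $-f$, and there are no symmetry factors. The number of graphs with $n$ edges is at most $C^n$ \cite{Tutte}.

We distinguish six vertices. $V_1$ is the ghost--gluon vertex and $V_2$ is the three-gluon vertex. $V_3$ and $V_4$ come from $\frac N2O_3$ and $\frac N2O_4$, where
\[
O_3=\Tr A_\mu A_\mu A_\nu A_\nu,\qquad O_4=\Tr A_\mu A_\nu A_\mu A_\nu .
\]
$V_5$ is the quark--gluon vertex and $V_6$ is the quark--source vertex. Their bare couplings are $X,X,X^2,-X^2,X,X$. Write $n_i$ for the valence of $V_i$. For a vertex $v$ of a graph, write $n_v$ for its valence and $[v]$ for the total dimension of its legs. Its vertex factor has degree $4-[v]\in\{0,1\}$ in the momenta. The full propagator of $\phi\in\{A,c,\psi\}$ is the free one times a series $P_\phi(X(k^2)^{-\eps/2})$.

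We use dimensional regularization in its usual form \cite{BM,Collins}. An amplitude is the analytic continuation of its Schwinger parametric integral, and equals that integral when it converges absolutely. Self-energy subgraphs may be integrated first, and scaleless graphs vanish. The next statement is the renormalizability of the theory \cite{tH73,BM,Collins}, together with the first coefficients \cite{LV}. Call a series \emph{regular} if it lies in $\mathbb C[f][[\eps,g]]$.

\begin{prop}\label{prop known}
There are series $Z_g,Z_A,Z_c,Z_\psi,Z_m\in1+g^2\eps^{-1}\mathbb C[f,\eps^{-1}][[g^2]]$ such that the following hold when $X=gZ_g$.
\begin{enumerate}
\item Each $P_\phi/Z_\phi$ is regular.
\item Pair a one-particle irreducible vertex function with a Schwartz function of four-dimensional external momenta. Multiply by $Z_\phi^{1/2}$ for each leg $\phi\neq m$, and by $Z_m/Z_g$ for a source leg. The result is regular.
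\item $Dg=\frac g2(\eps+B)$ and $DZ_\phi=\gamma_\phi Z_\phi$ for $\phi=A,c,\psi,m$, where $B$ and the $\gamma_\phi$ do not depend on $\eps$. Moreover
\[
B=\tfrac{22-4f}3g^2+\tfrac{136-52f}3g^4+\cdots,\quad
\gamma_A=\tfrac{13-4f}3g^2+\cdots,\quad \gamma_c=\tfrac32g^2+\cdots,\quad \gamma_\psi=O(g^4).
\]
\item The gluon self-energy is transverse.
\end{enumerate}
\end{prop}

The usual 't~Hooft coupling is $a=g_s^2N/16\pi^2=2g^2$. Its beta function, in both the $\mathrm{MS}$ and $\overline{\mathrm{MS}}$ schemes, is $-aB$. The series $\gamma_m$ is the mass anomalous dimension.

The free propagators are $S_\phi(k)/(k^2)^{b_\phi}$. Here $S_A=k^2\delta_{\mu\nu}-k_\mu k_\nu$, $S_c=1$, $S_\psi=-ik_\mu\gamma_\mu$, and $b_A=2$, $b_c=b_\psi=1$. Put $z_\phi=\Gamma(b_\phi+D)^{-1}P_\phi$. By Euler's integral, the full propagator is
\begin{equation}\label{schwinger}
\int_0^\infty\frac{d\alpha}\alpha\,\alpha^{2-[\phi]}S_\phi(\sqrt\alpha\,k)\,e^{-\alpha k^2}\,z_\phi(X\alpha^{\eps/2}).
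\end{equation}
For the source we put $z_m=(Z_m/Z_g)^2$.

\section{Skeletons and clusters}\label{sec clusters}

The \emph{legs} of a subgraph $H$ are the half-edges at its vertices which are not part of its edges. Their total dimension $[H]$ is an integer. The legs of a set of vertices are those of the induced subgraph. Write $L(H)$ for the loop number, and $U_H=\sum_T\prod_{e\notin T}\alpha_e$ for the Kirchhoff polynomial, where $T$ runs over spanning trees.

\begin{definition}
A skeleton is a graph $G$ as in Section~\ref{sec gauge}, with at least one edge and no self-loop, in which every proper nonempty set of vertices has at least three legs. Its external legs are those of a propagator or of some $V_i$. Its closure $\hat G$ is obtained by joining the external legs to a new vertex $\infty$ by auxiliary edges, which have Schwinger parameter $1$.
\end{definition}

By Dyson's decomposition, the loop corrections to an irreducible function are the sum of its skeletons with full propagators. We pair them with test functions $\chi(p)\exp(-\sum p_j^2)$, where $\chi$ is a polynomial tensor in the external momenta $p_j\in\mathbb R^4$.

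For vertex functions, fix $\chi_i$ whose pairing with $V_j$ is $\delta_{ij}$ whenever $V_j$ has the same legs as $V_i$. For self-energies, let $q$ be the quadratic polynomial with
\begin{equation}\label{test}
\int_0^\infty y^{j+1}q(y)e^{-2y}\,dy=2^{-j}\Gamma(j+2)(j-1)(j-2).
\end{equation}
Take $\chi$ to be $q(p^2)$ times $p^2\delta_{\mu\nu}-p_\mu p_\nu$ or $p_\mu p_\nu$ for the gluon, $p^2$ for the ghost, and $p_\mu\gamma_\mu$ for the quark. These test functions annihilate all covariant polynomials of degree at most $4-[G]$.

The \emph{integrand} of a skeleton is
\[
I_G(\alpha)=\int\chi(p)\prod_{v\in G}V_v\prod_{e\in G}\alpha_e^{2-[e]}S_e(\sqrt{\alpha_e}\,k_e)\;\exp\Big(-\sum_{e\in\hat G}\alpha_ek_e^2\Big),
\]
with the weights of the ghost and quark loops included. The integral is over the conserved momenta on $\hat G$. It equals $U_G^\eps$ times a polynomial in $\eps$ whose coefficients are rational in $\alpha$. Identities between integrands can therefore be checked for large even $d$, where they concern ordinary Gaussian integrals.

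From now on the $\alpha_e$, $e\in G$, are distinct and different from $1$. For a subgraph $H$, let $a(H)$ be the largest parameter of an edge and $b(H)$ the smallest parameter of a leg.

\begin{definition}
A cluster is a connected proper subgraph $H$ of $\hat G$, with at least one edge, such that $a(H)<b(H)$. It is divergent if $H\subseteq G$ and $[H]\le4$. For a divergent cluster, let $\tau_HI_G$ be the limit as $\xi\to0$ of $\xi^{-\eps L(H)}I_G$, with the parameters of the edges of $H$ multiplied by $\xi$.
\end{definition}

A cluster $H$ is a component of the subgraph $\{e:\alpha_e\le y\}$ exactly when $a(H)\le y<b(H)$. So two clusters are nested or have no common vertex, and $G$ contains at most as many clusters as edges.

\begin{lemma}\label{lem tau}
The limit $\tau_HI_G$ exists. It vanishes unless $H$ is a skeleton with the legs of some $V_i$, all in its outer face. In that case it is obtained by contracting $H$ to a vertex carrying $T_H$, the Taylor term of degree $4-[H]$ of the parametric integrand of $H$ in its leg momenta.
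\end{lemma}

\begin{proof}
The parametric integrand $\mathcal A_H$ of $H$, with leg momenta $k$, satisfies
\[
\mathcal A_H(\xi\alpha;k)=\xi^{([H]-4)/2+\eps L(H)}\mathcal A_H(\alpha;\xi^{1/2}k),
\]
and it has parity $(-1)^{[H]}$ in $k$. Note that $H$ has at most four legs.

Suppose first that the vertex set of $H$ has two legs. Then $G$ is a self-energy, and $H$ is $G$ or $G$ with one edge removed. The terms which do not tend to zero are covariant polynomials in $p$ of degree at most $4-[G]$. The test function annihilates them.

Otherwise $H$ is induced and has three or four legs. If $[H]=3$ the constant Taylor term vanishes by parity. So the limit exists and is given by $T_H$. If $H$ has a bridge, then each side has three legs of dimension one, so $[H]=4$ and $T_H=0$ by parity. If $H$ has four legs and some are ghosts, then the momentum of an antighost leg factors out, and again $T_H=0$. The remaining possibilities are the legs of the $V_i$.

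Finally, suppose a leg lies in an inner face of $H$. The vertices inside that face have at least three legs, all ending on $H$. Together with $H$ they form a set with at most one leg, which is impossible.
\end{proof}

\begin{lemma}\label{lem insert}
Contracting a proper cluster $H$ of the nonvanishing kind in Lemma~\ref{lem tau} gives a skeleton. Inserting a skeleton $H$ with matching legs at a vertex of a skeleton $G'$ gives a skeleton.
\end{lemma}

\begin{proof}
The first claim holds because $H$ is induced and vertex sets of $G/H$ come from vertex sets of $G$. For the second, insertion creates no bridge or self-loop. Let $Y$ be a proper nonempty vertex set with at most two legs. It must split the vertices of $H$. Since $H$ has no bridge, $Y$ has two legs and both lie on edges of $H$. The set $Y\cap H$ has at least three legs, so $Y\setminus H$ is nonempty. It has at least three legs, and they all end on $H$. Then $Y\cup H$ has at most one leg, which is impossible in $G'$.
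\end{proof}

\section{Weights}\label{sec weights}

Let $G$ be a skeleton with $n$ edges. For a vertex $v$ let $\alpha_v$ be the smallest parameter of an edge of $\hat G$ at $v$. Put $t_e=\log\alpha_e$, $t_v=\log\alpha_v$ and
\[
\Lambda=\sum_{v\in G}\ \sum_{e\ni v}(t_e-t_v),
\]
where the inner sum includes auxiliary edges.

\begin{definition}
The weight of a skeleton is
\[
W_G=\prod_{v\in G}\alpha_v^{(1-n_v/2)\eps}\prod_{H\text{ divergent}}(1-\tau_H)\,I_G .
\]
If $G$ has three or four legs and $a(G)<1$, define $W'_G$ in the same way with $\tau_G$ in place of $1-\tau_G$. Extend $W'_G$ by continuity to $a(G)=1$.
\end{definition}

Our aim is the following bound. Throughout, $|f|\le6$, and $C$ denotes constants independent of $G$ and $\alpha$.

\begin{prop}\label{prop bound}
Let $|\eps|\le1/40$. If $G$ has no quark lines, or if $\eps=0$, then
\[
|W_G|\le C^ne^{-\Lambda/20},
\]
and the same bound holds for $W'_G$ on $a(G)=1$. In the remaining cases the bounds hold with a constant depending on $G$ in place of $C^n$.
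\end{prop}

The proof uses only the degrees and the covariance of the vertex factors. So the bound also holds when these are taken from any fixed finite set of covariant tensors of the same degrees. We need three lemmas.

\begin{lemma}\label{lem Lambda}
We have $|t_e|,|t_v|\le\Lambda$. Every monomial $M$ of $U_G$ satisfies
\[
\Big|\log\Big(M\prod_v\alpha_v^{1-n_v/2}\Big)\Big|\le2\Lambda .
\]
For fixed $c>0$, the integrals of $e^{-c\Lambda}$ in the variables $t_e$, over $\mathbb R^n$ and over $\{\max t_e=0\}$, are at most $C^n$.
\end{lemma}

\begin{proof}
Follow a path starting on an auxiliary edge, where $t=0$. Each step between an edge and a vertex changes $t$ by a different term of $\Lambda$. This gives the first claim.

For the second, root the spanning tree belonging to $M$ at a vertex $o$, and let $e(v)$ be the edge from $v$ towards $o$. Since $2\sum_et_e=\Lambda+\sum_vn_vt_v$, the logarithm equals $\frac12\Lambda+t_o-\sum_{v\ne o}(t_{e(v)}-t_v)$.

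For the third, the sum of $|t_e-t_{e'}|$ over pairs of adjacent edges is at most $3\Lambda$. Choose a forest of such pairs which joins every edge to one where $t$ is fixed to be $0$, and integrate from the leaves.
\end{proof}

Let $U_*$ be the largest monomial of $U_{\hat G}$. It belongs to a minimal spanning tree, which restricts to a spanning tree of every cluster. Put
\[
\Omega=U_*^{-2}\prod_{e\in G}\alpha_e^{2-[e]}\prod_{v\in G}\alpha_v^{([v]-4)/2}.
\]

\begin{lemma}[Power counting]\label{lem power}
With products over clusters,
\[
\Omega=\prod_{H\subseteq G}\Big(\frac{a(H)}{b(H)}\Big)^{([H]-4)/2}\prod_{H\ni\infty}\Big(\frac{a(H)}{b(H)}\Big)^{[H]/2},\qquad
e^{-\Lambda}=\prod_H\Big(\frac{a(H)}{b(H)}\Big)^{\#\mathrm{legs}(H)}.
\]
\end{lemma}

\begin{proof}
For connected $H$, Euler's formula gives
\begin{equation}\label{euler}
-2L(H)+\sum_{e\in H}(2-[e])+\sum_{v\in H}\tfrac{[v]-4}2=\tfrac{[H]-4}2 .
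\end{equation}
Include in $\Omega$ the factors $\alpha_e^{2-[e]}=1$ of the auxiliary edges and the factor $\alpha_\infty^{[\infty]/2}=1$. The exponents now add up to zero. Hence $\log\Omega=-\int_0^\infty E(y)\,dy/y$, where $E(y)$ is the sum of the exponents of the parameters which are at most $y$. By \eqref{euler}, a cluster present at level $y$ contributes $([H]-4)/2$ to $E(y)$, or $2$ more if it contains $\infty$.

The second identity holds because a half-edge $(v,e)$ is a leg of a cluster at level $y$ exactly when $\alpha_v\le y<\alpha_e$.
\end{proof}

Let $\mathcal F$ be any set of divergent clusters. For $H\in\mathcal F\cup\{\hat G\}$, the \emph{level} $\bar H$ is $H$ with all smaller members of $\mathcal F$ contracted. The levels partition the edges. Let $\bar\ell(H)$ be the sum of the parameters of $\bar H$, and put
\[
\kappa=10^{-3},\qquad r_H=\kappa\,b(H)/\bar\ell(H).
\]
Let $\hat U$ be the product of the Kirchhoff polynomials of the levels. Let $\bar U$ be the same product with $\infty$ and the auxiliary edges deleted. Then $\hat U\ge U_*$, and $\bar U$ is a nonempty sum of at most $2^n$ monomials of $U_G$. Finally let $F(\xi)$ be $\prod_{H\in\mathcal F}\xi_H^{-\eps L(H)}$ times $I_G$ evaluated at the parameters $\alpha_e\prod_{H\ni e}\xi_H$.

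\begin{lemma}\label{lem disc}
$F$ extends holomorphically to the polydisc $|\xi_H|\le r_H$. There it satisfies
\[
|F|\le C^n\,\Omega\,\bar U^{\operatorname{Re}\eps}\prod_{H\in\mathcal F}r_H^{([H]-4)/2},
\]
with the same proviso on the constant as in Proposition~\ref{prop bound}.
\end{lemma}

\begin{proof}
Put $\zeta_H=\xi_H^{1/2}$, $\nu_e=\alpha_e^{1/2}\prod_{H\ni e}\zeta_H$ and $J_e=\nu_ek_e$. The Gaussian factor becomes $e^{-J\cdot J}$ and the propagator numerators become $S_e(J_e)$.

Let $e'$ be a leg of $H\in\mathcal F$. Let $H=H_1\subset\dots\subset H_j$ be the members of $\mathcal F$ which contain $H$ but not $e'$. The level $\bar H_{i+1}$ contains a leg of $H_i$, so $b(H_i)\le\bar\ell(H_{i+1})$. Also $b(H_j)\le\alpha_{e'}$. Therefore
\begin{equation}\label{chain}
r_{H_1}\cdots r_{H_j}\le\kappa^j\alpha_{e'}/\bar\ell(H).
\end{equation}

Consider a vertex factor of degree one at $v$, and multiply it by $\alpha_v^{1/2}\prod_{H\ni v}\zeta_H$. It becomes a linear form in the $J_e$ at $v$ whose coefficients are monomials in $\zeta$. These are bounded on the polydisc by \eqref{chain}, because $\alpha_v\le\bar\ell(H)$ for the smallest $H\ni v$.

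Next we separate the levels. Fix a spanning tree in each of them. The momenta on $\bar H$ are conserved except for the sources given by the legs of $H$. Route these sources through the tree. For $e\in\bar H$ we get
\[
k_e=l_e+\sum_{e'\text{ leg of }H}\sigma_{ee'}k_{e'},\qquad\sigma_{ee'}\in\{0,\pm1\},
\]
where $l$ is conserved on each level. The change of variables from $k$ to $l$ is unimodular. With $J'_e=\nu_el_e$ it reads $J=J'+\mathcal NJ$.

The entries of $\mathcal N$ are polynomial in $\zeta$. On the polydisc, \eqref{chain} gives $|\nu_e/\nu_{e'}|^2\le\kappa^j\alpha_e/\bar\ell(H)$ with $j=j(H,e')$. Since $H$ has at most four legs, Cauchy--Schwarz gives
\[
\sum_{e\in\bar H}|(\mathcal NJ)_e|^2\le4\sum_{e'\text{ leg of }H}\kappa^{j(H,e')}|J_{e'}|^2 .
\]
A half-edge and a value of $j$ determine $H$. Summing over $H$, we find
\[
\|\mathcal N\|^2\le8\kappa/(1-\kappa)<1/100 .
\]

For positive $\zeta$, each of the first four spacetime components of $J'$ ranges over a real subspace $\mathcal K$ of the edge space. This subspace does not depend on $\zeta$, because $\nu_e/\alpha_e^{1/2}$ is constant on each level. Each of the other $-2\eps$ components ranges over the subspace $\mathcal K'\subseteq\mathcal K$ where the auxiliary momenta vanish. By the matrix-tree theorem, the Jacobian for one component is the product of the Kirchhoff polynomials of the levels to the power $-1/2$. Collecting the powers of $\zeta$ by \eqref{euler}, we obtain
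\begin{equation}\label{F}
F=\Omega\,(U_*/\hat U)^2\,\bar U^\eps\prod_H\zeta_H^{[H]-4}\;\Phi(\zeta).
\end{equation}
Here $\Phi$ is the integral of the rescaled numerator times $e^{-J\cdot J}$, with $J=(1-\mathcal N)^{-1}J'$, for the measure in which $e^{-J'\cdot J'}$ has integral $1$.

We claim that $\Phi$ is holomorphic in $\zeta$ on the polydisc and bounded by $C^n$. Suppose there are no quarks. Split each scalar product into its four-dimensional part and the rest. The numerator is then a sum of at most $C^n$ monomials in such products of the $J_e$, with coefficients at most $C^n$. Each $J_e$ occurs at most $m_0$ times in a monomial, for a fixed $m_0$.

Write a monomial as the mixed derivative at $y=0$ of $\exp(\sum_iy_iJ_{e_i}\cdot J_{e'_i})$, with one variable $y_i$ for each factor. The integral of this exponential against $e^{-J\cdot J}$ is
\[
\det(Q|_{\mathcal K})^{-2}\det(Q'|_{\mathcal K'})^{\eps},
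\]
where the quadratic forms $Q$ and $Q'$ both have the shape $(1-\mathcal N^T)^{-1}(1-Y)(1-\mathcal N)^{-1}$. If all $|y_i|\le1/(10m_0)$, then $\|Y\|\le1/10$. So $Q$ and $Q'$ are within $1.1/0.81-1<1/2$ of the identity. The logarithms of the determinants are therefore holomorphic and $O(n)$. Cauchy's estimate in $y$ proves the claim.

With quarks, the same argument applies after the Dirac traces are taken, with a constant depending on $G$. If $\eps=0$ the Dirac matrices are $4\times4$ matrices, so the numerator is at most
\[
C^n\prod_e(1+|J_e|)^{m_0}\le C^ne^{|J'|^2/4}.
\]
Since $\operatorname{Re}J\cdot J\ge|J'|^2/2$, we again have $|\Phi|\le C^n$.

By its definition, $F$ is a rational function of $\xi$ times the $\eps$th power of a polynomial with constant term $\bar U>0$. So \eqref{F} is even in each $\zeta_H$. It has no pole at $\xi_H=0$ by Lemma~\ref{lem tau}. The stated bound holds on the torus $|\xi_H|=r_H$ by \eqref{F}, and inside by the maximum principle.
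\end{proof}

In particular the $\tau_H$ commute, since $\tau_H$ is evaluation at $\xi_H=0$.

\begin{proof}[Proof of Proposition~\ref{prop bound}]
Let $\ell(H)=\sum_{e\in H}\alpha_e$. Call a divergent cluster \emph{tight} if $\kappa b(H)\ge2\ell(H)$, and \emph{loose} otherwise. The intervals $[a(H),b(H))$ of the clusters containing a given edge are disjoint. Hence
\begin{equation}\label{loose}
\sum_{H\text{ loose}}\log\frac{b(H)}{a(H)}\le\frac2\kappa\sum_{H\subseteq G}\int_{a(H)}^{b(H)}\frac{\ell(H)\,dy}{y^2}\le\frac2\kappa\sum_{e\in G}\int_{\alpha_e}^\infty\frac{\alpha_e\,dy}{y^2}=\frac{2n}\kappa .
\end{equation}

Expand the factors $1-\tau_H$ of the loose clusters. This gives at most $2^n$ terms. For one term, apply Lemma~\ref{lem disc} with $\mathcal F$ consisting of the tight clusters and those loose clusters where $\tau_H$ was chosen. A tight cluster has $r_H\ge2$, so by Cauchy's estimate $1-\tau_H$ gains a factor $2/r_H$.

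Let $|\bar H|$ be the number of edges of $\bar H$, so that $\bar\ell(H)\le|\bar H|a(H)$. Including its factor in $\Omega$ from Lemma~\ref{lem power}, a divergent cluster contributes at most
\[
2\Big(\frac{|\bar H|}\kappa\Big)^2\frac{a(H)}{b(H)},\qquad\frac{|\bar H|}\kappa,\qquad\text{or}\qquad\frac{b(H)}{a(H)},
\]
according as it is tight, loose and in $\mathcal F$, or not in $\mathcal F$. We have $\prod_{H\in\mathcal F}|\bar H|\le2^n$. By \eqref{loose}, we may therefore replace each contribution by $a(H)/b(H)$, at a total cost of $C^n$.

Now every cluster carries $a(H)/b(H)$ to a power at least $[H]/10\ge\#\mathrm{legs}(H)/10$. By Lemma~\ref{lem power} the product is at most $e^{-\Lambda/10}$. By Lemma~\ref{lem Lambda}, the remaining factor $(\bar U\prod_v\alpha_v^{1-n_v/2})^{\operatorname{Re}\eps}$ is at most $2^ne^{\Lambda/20}$. This bounds $W_G$. When $a(G)$ is close to $1$ the cluster $G$ is loose, so $W'_G$ is, up to sign, a sum of some of the same terms.
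\end{proof}

\section{Cluster decomposition}\label{sec decomposition}

Each skeleton will now play the part of a primitive, with an insertion place at every edge and every vertex. Its regularized integrals are
\[
K_G(\rho;\eps)=\int_{\mathbb R^n}W_G\prod_e\alpha_e^{\rho_e}\prod_v\alpha_v^{\rho_v}\,dt,\qquad
K'_G(\rho;\eps)=\int_{\max t_e=0}W'_G\prod_e\alpha_e^{\rho_e}\prod_v\alpha_v^{\rho_v}\,dt .
\]
They are holomorphic near $0$ by Proposition~\ref{prop bound} and Lemma~\ref{lem Lambda}.

\begin{definition}
The running vertex $u_i$ is the bare coupling of $V_i$ plus
\[
\sum_G\int_{a(G)<1}\tau_GI_G\prod_ez_e(X\alpha_e^{\eps/2})\,dt .
\]
Here $G$ runs over the skeletons with the legs of $V_i$, with bare couplings at their vertices and test tensor $\chi_i$.
\end{definition}

Let $\Psi_i$ be the irreducible function with the legs of $V_i$, paired with the test function of $\chi_i$. In $K_G\langle z,u\rangle$ we insert $z_\phi$ at each edge of type $\phi$ and $u_j$ at each vertex $V_j$.

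\begin{prop}\label{prop DSE}
At each order in $X$, the integrals defining $u_i$ converge for small $\eps>0$ and are meromorphic at $\eps=0$. There are functions $c_\phi$, holomorphic and nonzero at $0$, such that
\begin{align}
\big(D-(\tfrac{n_i}2-1)\eps\big)u_i&=\sum_GK'_G\langle z,u\rangle,\label{flow}\\
\Psi_i-u_i&=\sum_GK_G\langle z,u\rangle,\label{vertex}\\
c_\phi(D)\,D\,(1/P_\phi)&=\sum_GK_G\langle z,u\rangle,\label{self}\\
0&=\sum_GK_G\langle z,u\rangle .\label{long}
\end{align}
Each sum is over the skeletons with the appropriate legs. For the gluon, \eqref{self} uses the transverse test tensor and \eqref{long} the longitudinal one.
\end{prop}

\begin{proof}
Write $1=\tau_H+(1-\tau_H)$ for the largest divergent clusters. In the second term, repeat this inside $H$, and continue. This gives
\begin{equation}\label{partition}
1=\sum_{\mathcal S}\ \prod_{H\in\mathcal S}\tau_H\prod_{H'}(1-\tau_{H'}),
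\end{equation}
where $\mathcal S$ runs over the sets of disjoint divergent clusters, and $H'$ over the divergent clusters contained in no member of $\mathcal S$.

Apply \eqref{partition} to $I_G$, and take a nonzero term with $\mathcal S\neq\{G\}$. Contract the members of $\mathcal S$. By Lemmas~\ref{lem tau} and~\ref{lem insert} we obtain a skeleton $G'$, and the $H'$ become exactly its divergent clusters. Conversely, $(G,\alpha,\mathcal S)$ is recovered from $G'$ and its parameters as follows. At each vertex $v$ we either keep the bare vertex or insert a skeleton $H$ with $a(H)<\alpha_v$. These choices are independent.

Consider the sum at $v$ of the bare vertex and the integrated $T_H$. It is a covariant tensor of degree $4-[v]$, and we claim that it is a combination of the $V_i$. Rotating the disc permutes the graphs $H$. So does reflecting the disc and reversing the quark loops, which gives a sign for each trivalent vertex.
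\begin{itemize}
\item For three gluons the sum is therefore totally antisymmetric, and so is a multiple of $V_2$.
\item For four gluons it is cyclically invariant, and so is a combination of $V_3$ and $V_4$.
\item For the ghost vertex it is a multiple of the antighost momentum, with opposite signs in the two cyclic orders.
\item For the quark vertices, covariance leaves only $\gamma_\mu$ and $1$.
\end{itemize}
The tensor $T_H$ is homogeneous of degree $\eps L(H)$ in the parameters of $H$, and the bare couplings of $H$ contribute $X^{n_v-2+2L(H)}$. So the sum at $v$ is
\begin{equation}\label{running}
\sum_i\alpha_v^{(1-n_i/2)\eps}\,u_i(X\alpha_v^{\eps/2})\,V_i .
\end{equation}

By \eqref{bracket} and \eqref{schwinger}, integrating over the parameters of $G'$ gives $K_{G'}\langle z,u\rangle$. For vertex functions, the bare vertex and the terms $\mathcal S=\{G\}$ give $u_i$, which proves \eqref{vertex}. To get \eqref{flow}, differentiate \eqref{running} in $\log\alpha_v$ at $\alpha_v=1$. This restricts the defining integral to $a(G)=1$, where we apply \eqref{partition} to the clusters other than $G$.

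For a self-energy, the term of order $X^k$ carries $(p^2)^{-\rho}$ with $\rho=k\eps/2$. Its pairing is a nonzero constant times \eqref{test}, with $j=2-\rho$ for the gluon and ghost and $j=1-\rho$ for the quark. This has a simple zero at $\rho=0$, which gives \eqref{self}. Transversality gives \eqref{long}.

It remains to justify the rearrangement at a fixed order in $X$. We use induction on the number of edges. The integral of each $T_H$ over $a(H)<\alpha_v$ converges absolutely and is a constant times $\alpha_v^{O(\eps)}$. For small $\eps>0$, the integrals over the parameters of $G'$ then converge absolutely by Proposition~\ref{prop bound} and Lemma~\ref{lem Lambda}. This includes the integral over $a(G)=1$. The integral over $a(G)<1$ follows from it, because its integrand is homogeneous of degree a positive multiple of $\eps$. Meromorphy follows recursively from \eqref{flow}.
\end{proof}

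\section{Bridge equation}\label{sec bridge}

We now trade the derivatives in \eqref{bracket} for steps of the renormalization group recursion. Put
\[
\theta_\phi=\frac{Dz_\phi}{z_\phi},\qquad\sigma_i=\frac12\sum_\phi\theta_\phi,\qquad h_i=u_i\prod_\phi z_\phi^{1/2},
\]
where the sum and the product are over the legs of $V_i$. For a kernel $K=K_G$ or $K'_G$ define
\[
[K]=\sum_jK_j(\eps)\prod_e\big((D+\theta_e)^{j_e}1\big)\prod_v\big((D-\sigma_v)^{j_v}h_v\big).
\]
The next identity resembles the bridge equation of \cite{HY}.

\begin{lemma}[Bridge equation]\label{lem bridge}
With the product over the external legs,
\[
K\langle z,u\rangle\prod_\phi z_\phi^{1/2}=[K].
\]
\end{lemma}

\begin{proof}
We have $D^jz_e=z_e(D+\theta_e)^j1$ and $D^ju_v=(\prod z^{-1/2})(D-\sigma_v)^jh_v$. Substitute into \eqref{bracket}. The factors $z$ of the internal edges cancel.
\end{proof}

\begin{lemma}\label{lem regular}
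The series $\theta_\phi$ and $h_i$ are regular. For $\phi\ne m$, the series $z_\phi/Z_\phi=1+O(g^2)$ is regular.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop known}, $D$ preserves regular series and raises the total degree in $(\eps,g)$. So
\[
z_\phi/Z_\phi=\Gamma(b_\phi+D+\gamma_\phi)^{-1}(P_\phi/Z_\phi)
\]
is regular. Hence so are
\begin{equation}\label{theta}
\theta_\phi=\gamma_\phi+D\log(z_\phi/Z_\phi)\quad(\phi\neq m),\qquad\theta_m=2\gamma_m+B .
\end{equation}
By \eqref{vertex} and Proposition~\ref{prop known}(2), the series $h_i+\sum_G[K_G]$ is regular. Every skeleton has $\sum_v(n_v-2)=n_i-2+2L(G)$ with $L(G)\geq1$. So the coefficient of $g^{n_i-2+k}$ in $\sum_G[K_G]$ involves only the coefficients of $g^{n_j-2+k'}$ in the $h_j$ with $k'\le k-2$. Induction on $k$ finishes the proof.
\end{proof}

Put $p_\phi=P_\phi/z_\phi=\Gamma(b_\phi+D+\theta_\phi)1$. Equations \eqref{flow}, \eqref{self} and \eqref{long} become the following identities between regular series:
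\begin{align}
\big(D-\sigma_i-(\tfrac{n_i}2-1)\eps\big)h_i&=\sum_G[K'_G],\tag{$\mathrm V_i$}\\
c_\phi(D-\theta_\phi)\,(D-\theta_\phi)\,(1/p_\phi)&=\sum_G[K_G],\tag{$\mathrm P_\phi$}\\
0&=\sum_G[K_G].\tag{$\mathrm T$}
\end{align}

\section{Fixed points and main results}\label{sec main}

We specialize in two ways, with $s$ a formal variable.
\begin{itemize}
\item[(YM)] Put $f=0$ and $\eps=-B(s)$. Discard the quarks and the source.
\item[(BZ)] Put $\eps=0$ and $f=f(s)$, where $f(s)=\frac{11}2-\frac{75}2s^2+\cdots$ solves $B(s,f(s))=0$.
\end{itemize}
In both cases Proposition~\ref{prop bound} holds with the constant $C^n$. Substitute also $g=s(1+\eta)$ with $\eta^2=0$. Since $Dg=\frac g2(\eps+B)$, this substitution turns $D$ into $\omega\eta\partial_\eta$, where
\[
\omega=\tfrac s2\,\partial_gB\big|_{g=s}
\]
is, up to sign, the slope of the beta function at the fixed point. Write $y^0+\eta y^1$ for the image of a regular series $y$. By \eqref{theta}, $\theta^0_\phi$ is the value of $\gamma_\phi$ at the fixed point for $\phi\ne m$. In case (BZ), $\theta_m^0$ is the value of $2\gamma_m$.

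\begin{lemma}\label{lem analytic}
In each of $(\mathrm V_i)$, $(\mathrm P_\phi)$ and $(\mathrm T)$, the coefficient of $\eta^0$ is a convergent series in $\theta^0$, $h^0$, $\eps$ and $f-f|_{s=0}$. The coefficient of $\eta^1$ is a linear form in $(\theta^1,h^1)$. The coefficients of this form are convergent series in the same variables and $\omega$.
\end{lemma}

\begin{proof}
After the substitution,
\[
e^{t(D+\theta)}y=e^{t\theta^0}\Big(y^0+\eta\,y^1e^{\omega t}+\eta\,y^0\theta^1\frac{e^{\omega t}-1}\omega\Big).
\]
So $[K_G]$ is the Taylor expansion of the integral of $W_G$ against a product of such factors, one for each edge and vertex. The prefactors combine to the exponential of
\[
\sum_e\theta_e^0t_e-\sum_v\sigma_v^0t_v=\frac12\sum_v\sum_{e\ni v}\theta_e^0(t_e-t_v),
\]
which has modulus at most $\frac12\Lambda\max|\theta_\phi^0|$. Since $\eta^2=0$, the variable $\omega$ enters at only one place in each term, and costs at most $(1+\Lambda)e^{|\omega|\Lambda}$.

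By Proposition~\ref{prop bound} and Lemma~\ref{lem Lambda}, the integrals are thus holomorphic and bounded by $C^n$ on a neighbourhood of the origin which does not depend on $G$. The same holds for $K'_G$. There are at most $C^n$ skeletons with $n$ edges, and each term contains at least $n/2-1$ factors $h^0$. So the sums over $G$ converge uniformly for small $h^0$. The left hand sides involve only values and divided differences of holomorphic functions.
\end{proof}

The running vertices are not gauge invariant. We must therefore check that the gauge theory is a nondegenerate solution of these equations, and this needs one calculation. For a one-loop skeleton all proper subtractions vanish by Lemma~\ref{lem tau}. So $K'_G(0;0)$ is the residue of its ultraviolet pole in $\eps$. Give $V_3,V_4$ the couplings $w_3,w_4$ and the other vertices the coupling $1$. Let $R_3,R_4$ be the total residues along $V_3,V_4$ of the one-loop four-gluon graphs.

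\begin{lemma}\label{lem loop}
At $(w_3,w_4)=(1,-1)$,
\[
\frac{\partial(R_3,R_4)}{\partial(w_3,w_4)}=\begin{pmatrix}1/2&4\\7/4&-5/2\end{pmatrix}.
\]
Its eigenvalues $-1\pm\frac12\sqrt{37}$ are irrational.
\end{lemma}

\begin{proof}
Use a constant background $A$. The gluon loop is $\frac12\Tr\log$ of the fluctuation operator on transverse modes, and $\int d^dk\,\pi^{-d/2}|k|^{-4}$ has ultraviolet residue $1$. Single traces arise when all factors $A$ act by left multiplication, or all by right multiplication. This gives a factor $2N$. The part acting on the left is
\[
(k^2-2k\cdot A)\delta_{\mu\nu}+M_{\mu\nu},\qquad M_{\mu\nu}=w_3(\delta_{\mu\nu}A_\lambda A_\lambda+A_\mu A_\nu)+2w_4A_\nu A_\mu .
\]
Let $\hat k=k/|k|$ and $\Pi_{\mu\nu}=\delta_{\mu\nu}-\hat k_\mu\hat k_\nu$. Write $\mathbb E$ for the average over the unit sphere in $\mathbb R^4$. Expanding the logarithm gives
\begin{equation}\label{R}
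R_3O_3+R_4O_4=-\mathbb E\Tr(\Pi M\Pi M)+8\,\mathbb E\Tr\big((\hat k\cdot A)^2\Pi M\big)+\cdots,
\end{equation}
where the traces include the vector indices and the omitted terms do not depend on $w_3,w_4$. Put $S=\mathbb E\Tr(\hat k\cdot A)^4=(2O_3+O_4)/24$. Using $\mathbb E\,\hat k_\mu\hat k_\nu=\delta_{\mu\nu}/4$ we find
\begin{align*}
\mathbb E\Tr(\Pi M\Pi M)&=(5w_3^2+3w_3w_4+2w_4^2)O_3+2w_3w_4O_4+(w_3+2w_4)^2S,\\
\mathbb E\Tr\big((\hat k\cdot A)^2\Pi M\big)&=(w_3+\tfrac12w_4)O_3-(w_3+2w_4)S .
\end{align*}
At $(1,-1)$ the derivatives of \eqref{R} are $O_3+2O_4-6S$ and $5O_3-2O_4-12S$. These are the columns of the matrix.
\end{proof}

\begin{example}
As a check, take $f=0$. The terms omitted in \eqref{R} are $-24S$ from the gluon box and $S$ from the ghost box. At $(1,-1)$ the total is $2O_4-16S=-\frac43(O_3-O_4)$. This is proportional to the Yang--Mills vertex. Its coefficient is the one required by $(\mathrm V_3)$ and Proposition~\ref{prop known}, since $B-2\gamma_A=-\frac43g^2+\cdots$.
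\end{example}

Let $x=h_1^0=s+O(s^3)$. We regard all series in $s$ as series in $x$.

\begin{lemma}\label{lem fixed}
The series $\theta_\phi^0$, $h_i^0$ for $i\le5$, $\eps$ and $f$ converge as series in $x$.
\end{lemma}

\begin{proof}
Put $h_i^0=x^{n_i-2}w_i$, $\theta_\phi^0=x^2\vartheta_\phi$ and $\eps=x^2\vartheta_0$. At $x=0$, Proposition~\ref{prop known} gives
\[
(w_1,\dots,w_5)=(1,1,1,-1,1),\qquad\vartheta_c=\tfrac32,\qquad\vartheta_\psi=0,\qquad\vartheta_A+\vartheta_0=-3 .
\]
Here $\vartheta_A=13/3$ in case (YM) and $\vartheta_A=-3$ in case (BZ).

Take the $\eta^0$ part of each equation. Equation $(\mathrm V_6)$ is linear and homogeneous in $h_6^0$, and we divide it by $x^2h_6^0$. We divide each other equation by $x^r$, where $r$ is its number of legs. By Lemma~\ref{lem analytic} the resulting equations are holomorphic in $x$, $w$, $\vartheta$ and $f$. At $x=0$ only the one-loop skeletons remain, and the left side of $(\mathrm P_\phi)$ is $-c_\phi(0)\vartheta_\phi$.

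We show that the Jacobian at $x=0$ is block triangular and invertible. Each equation in the following list involves only the unknown which it determines and earlier ones. The $C_j$ are constants. Steps (3), (5) and (7) are omitted in case (YM).
\begin{enumerate}
\item $(\mathrm T)$ reads $C_1w_2^2+C_2=0$, because the quark loop is transverse. The longitudinal part of the ghost loop is a nonzero multiple of
\[
\int\frac{(p\cdot k)\,(p\cdot(k+p))}{k^2(k+p)^2}\,d^dk=-\frac{(p^2)^2}4\int\frac{d^dk}{k^2(k+p)^2}.
\]
This has a pole at $\eps=0$, which cancels the simple zero of \eqref{test}. So $C_2\ne0$, and $w_2=1$ is a simple root.
\item $(\mathrm P_c)$ determines $\vartheta_c$.
\item $(\mathrm P_\psi)$ reads $\vartheta_\psi=C_3w_5^2$. Since $\gamma_\psi=O(g^4)$ we have $C_3=0$. This determines $\vartheta_\psi$.
\item $(\mathrm V_1)$ expresses $\frac12(\vartheta_A+\vartheta_0)+\vartheta_c$ in terms of $w_2$. This determines $\vartheta_A+\vartheta_0$.
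\item The only planar one-loop graph for $V_5$ is the triangle with a three-gluon vertex. So $(\mathrm V_5)$ reads $-(\frac12\vartheta_A+\vartheta_\psi)w_5=C_4w_2w_5^2$. The coefficient on the left is $3/2$, so $w_5=1$ is a simple root.
\item $(\mathrm P_A)$ reads $\vartheta_A=C_5w_2^2+C_6-\frac43fw_5^2$. This determines $\vartheta_A$ in case (YM). In case (BZ), $\vartheta_A$ is known from (4), and it determines $f$.
\item $(\mathrm V_6)$ determines $\vartheta_m$.
\item $(\mathrm V_3)$ and $(\mathrm V_4)$ determine $w_3$ and $w_4$. Up to sign, their diagonal block is the matrix of Lemma~\ref{lem loop} plus $2\vartheta_A+\vartheta_0$ times the identity. This number is $4/3$ or $-6$, so the block is invertible.
\end{enumerate}
By the implicit function theorem, these equations have exactly one formal solution with the given values at $x=0$, and it converges.
\end{proof}

\begin{lemma}\label{lem omega}
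The series $\omega$ converges as a series in $x$.
\end{lemma}

\begin{proof}
Take the $\eta^1$ parts of $(\mathrm V_i)$ for $i\le5$ and of the $(\mathrm P_\phi)$. They form a square homogeneous linear system for the corresponding $h_i^1$ and $\theta_\phi^1$. By Lemmas~\ref{lem analytic} and~\ref{lem fixed}, its determinant is a convergent series $\mathcal D(x,\omega)$ in two independent variables.

At $x=0$ we have $h^0=\theta^0=\eps=0$. The right hand sides then vanish, because a skeleton has at least two vertices. The left hand sides are $\omega h_i^1$ and $-c_\phi(\omega)\Gamma(b_\phi+\omega)\theta_\phi^1$. So $\mathcal D(0,\omega)$ is not identically zero.

The system has a nonzero solution, since $h_1^1=s+\cdots$. Hence $\mathcal D(x,\omega(x))=0$, with $\omega(0)=0$. By Weierstrass preparation, $\omega(x)$ is a root of a monic polynomial with convergent coefficients. It converges by the Newton--Puiseux theorem.
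\end{proof}

\begin{thm}\label{thm YM}
In Yang--Mills theory at $N=\infty$, the minimally subtracted beta function has positive radius of convergence in the 't~Hooft coupling. Equivalently, its $L$-loop coefficient is bounded in modulus by $C^L$. The same holds for the gluon and ghost anomalous dimensions in Landau gauge.
\end{thm}

\begin{proof}
Use case (YM). From $\eps=-B(s)$ and $\omega=\frac s2B'(s)\neq0$ we get
\[
\frac d{dx}\log\frac{s}{x}=-\frac1{2\omega}\frac{d\eps}{dx}-\frac1x .
\]
The left side is a power series. The right side is a convergent Laurent series, by Lemmas~\ref{lem fixed} and~\ref{lem omega}. So $s(x)$ converges, and so does its inverse $x(s)$. Therefore $B(s)=-\eps(x(s))$ and $\gamma_\phi(s)=\theta_\phi^0(x(s))$ converge.
\end{proof}

\begin{thm}\label{thm BZ}
In the Veneziano limit of massless QCD, the Banks--Zaks expansions of the slope $\omega$ of the beta function and of the mass anomalous dimension $\gamma_m$ have positive radius of convergence in $11/2-f$. The same holds for the gluon, ghost and quark anomalous dimensions in Landau gauge.
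\end{thm}

\begin{proof}
Use case (BZ). By Lemmas~\ref{lem fixed} and~\ref{lem omega}, all these quantities converge as series in $x$. So does $11/2-f=\frac{75}2x^2+\cdots$. Hence $x$ is a convergent series in $(11/2-f)^{1/2}$, and substituting it gives the result.
\end{proof}

\section{Conclusion}

The sum of all planar graphs satisfies Dyson--Schwinger equations of the kind solved in \cite{HY}, with one kernel for each skeleton. The kernels are exponentially bounded, and at a fixed point the expansion in their Taylor coefficients can be summed. This proves convergence of the beta function of planar Yang--Mills theory, and of the Banks--Zaks exponents of planar QCD. Our constants are crude and give no useful value for either radius.

\medskip

The main case left open is the minimally subtracted beta function for $f\ne0$, together with the scheme dependent series for the Banks--Zaks coupling. Our argument would need Proposition~\ref{prop bound} with quarks and $\eps\ne0$, and Dirac traces are an obstacle. For example, the normalized trace of $(\gamma_\mu\otimes\gamma_\mu)^n$ is the $n$th derivative of $(\cosh y)^d$ at $y=0$. For non-integer $d$ this grows factorially along even $n$. We do not know whether such terms cancel in the sum over graphs.

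It would also be worthwhile to treat the higher orders in $1/N$. There the double-trace quartic vertices enter, and Lemma~\ref{lem loop} would have to be extended to include them.

\end{document}
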